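\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{xpl}{Example}

\begin{document}

\title{Leafwise Smoothings,\\ Anosov Diffeomorphisms, and\\ Exotic 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every topological conjugacy between Anosov diffeomorphisms of closed
4-manifolds is proved to be a uniform limit of diffeomorphisms which
intertwine the two maps up to smooth isotopy. Consequently, no exotic
4-torus can carry an Anosov diffeomorphism, although many exotic tori of
higher dimension do.
\end{abstract}

\section{Introduction}

In 1967, Smale \cite{Sm67} asked for a classification of the Anosov
diffeomorphisms of closed manifolds. The basic examples are the hyperbolic
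affine maps of tori and other infranilmanifolds, and Franks \cite{Fr} and
Manning \cite{Ma} proved that, up to topological conjugacy, these spaces
carry no others. However, a topological conjugacy need not respect the
smooth structure. Farrell and Jones \cite{FJ} found Anosov diffeomorphisms
on manifolds of dimension $\geq 7$ which are homeomorphic, but not
diffeomorphic, to tori; further examples are due to Farrell and Gogolev
\cite{FG}. Nothing of the kind can happen in dimension $\leq 3$, where
smooth structures are unique. In dimension 4, where exotic structures are
most abundant and ordinary smoothing theory fails, the question has, to
our knowledge, remained open.

We will prove that the topological conjugacy class of a 4-dimensional
Anosov diffeomorphism determines both the smooth manifold and, up to
conjugation, the smooth isotopy class of the map. The point is that the
stable and unstable leaves have dimension at most 3, so that a conjugacy
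can be smoothed along either foliation separately. Neither smoothing is
under any control in the transverse direction. But if one is imposed in
the distant future, and the other in the distant past, they together
determine a diffeomorphism. It will follow that a homotopy 4-torus which
admits an Anosov diffeomorphism is diffeomorphic to $T^4$.

\section{Leafwise Smoothings}

\begin{defn}
Let $O\subset \R^d\times\R^m$ be open. A {\em sliced smoothing} of $O$ is
a smooth structure on the topological manifold $O$ for which the
projection $O\to\R^m$ is a smooth submersion.
\end{defn}

\begin{xpl}
Call a map $\phi:O\to \R^d\times\R^m$ {\em sliced} if it has the form
$\phi(\xi,t)=(\phi_t(\xi),t)$. Any sliced local homeomorphism pulls the
standard smooth structure back to a sliced smoothing of $O$. We will say
that a continuous sliced map is {\em regular} if $\partial_\xi\phi_t$
exists, is invertible, and is continuous in $(\xi,t)$. By the inverse
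function theorem with parameters, regular maps are local homeomorphisms.
\end{xpl}

We will need the following form of the parametrized smoothing theorem for
manifolds of low dimension.

\begin{thm}\label{ext}
Let $d\leq 3$, let $Z\subset\R^d\times\R^m$ be closed, and let
$K\subset\R^d\times\R^m$ be compact. Then any sliced smoothing of a
neighborhood of $Z$ coincides, near $Z$, with a sliced smoothing of a
neighborhood of $Z\cup K$.
\end{thm}

In the literature this appears in simplicial language. The sliced
families of germs of smoothings along a compact set $B\subset\R^d$ form a
Kan complex ${\mathcal S}(B)$. For $d\neq 4$, the restriction maps
${\mathcal S}(B)\to{\mathcal S}(A)$, $A\subset B$, are fibrations, and
${\mathcal S}(B)$ is homotopy equivalent to the complex of germs along $B$
of maps to $\mathrm{Top}(d)/\mathrm{O}(d)$; see Kirby and Siebenmann
\cite[Essays II and V]{KS}, and compare \cite{BL}. For $d\leq 3$, the
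space $\mathrm{Top}(d)/\mathrm{O}(d)$ is contractible
\cite[Essay V, \S 5]{KS}, by virtue of the theorems of Smale \cite{Sm59}
and Hatcher \cite{Ha}. The restriction maps are therefore trivial
fibrations, and a germ of sliced smoothing along the boundary of any cell
of a cubical grid in $\R^d\times\R^m$ extends over that cell. To obtain
Theorem \ref{ext}, take a grid so fine that the cubes meeting both $K$
and $Z$ lie in the given neighborhood, and extend, one cell at a time,
over the other cubes which meet $K$.

\medskip

From now on, $f:M\to M$ and $g:N\to N$ will be $C^\infty$ Anosov
diffeomorphisms of closed connected manifolds, and $h:M\to N$ will be a
homeomorphism with
$$h\circ f=g\circ h .$$
On either manifold we write $E^u\oplus E^s$ for the invariant splitting,
$v=v^u+v^s$ for the corresponding decomposition of a vector, and $d^u$ for
the distance along unstable leaves. We fix smooth metrics and a number
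$\lambda<1$ such that $\|Df|_{E^s}\|\leq\lambda$ and
$\|Df^{-1}|_{E^u}\|\leq\lambda$, and likewise for $g$. The letter $C$ will
denote various positive constants.

Let us recall some standard facts \cite{HPS,KH}. The unstable foliation is
covered by continuous charts $\iota:\R^u\times\R^s\to M$ for which the
plaques $\xi\mapsto\iota(\xi,t)$ are $C^1$ embeddings of uniformly bounded
$d^u$-diameter, with $\partial_\xi\iota$ continuous. The map
$y\mapsto(\exp_x^{-1}y)^u$ identifies the local unstable disk
$W^u_{\rm loc}(x)$ with a ball in $E^u_x$, and its inverse $\kappa_x$
depends continuously on $x$ in the $C^1$ topology. Moreover, after slightly
increasing $\lambda$, there is a $\delta_0>0$ with the following
properties.
\begin{itemize}
\item[(A)] If $d(f^{-j}x,f^{-j}y)\leq\delta_0$ for all $j\geq 0$, then
$y\in W^u_{\rm loc}(x)$.
\item[(B)] If $d(f^jx,f^jy)\leq\delta_0$ for $p\leq j\leq q$, then, for
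these $j$,
$$d(f^jx,f^jy)\leq C\lambda^{\min(j-p,\,q-j)}
\bigl(d(f^px,f^py)+d(f^qx,f^qy)\bigr).$$
\item[(C)] If $d(f^{-j}x,f^{-j}y)\leq\delta_0$ for $0\leq j\leq n$, then
the point $z$ of $W^u_{\rm loc}(x)\cap W^s_{\rm loc}(y)$ satisfies
$d^u(x,z)\leq C\,d(x,y)$ and $d(z,y)\leq C\lambda^n$.
\end{itemize}
We may assume that the same statements hold for $g$. By (A) and invariance
of domain, the ranks $u$ and $s$ of $E^u$ and $E^s$ are the same for $f$
and $g$.

\begin{defn}
The space $C^1_u(M,N)$ consists of those continuous maps $a:M\to N$ which
are $C^1$ along the unstable leaves of $f$, and whose leafwise derivative
$D^ua:E^u\to TN$ is continuous. It carries the topology of uniform
convergence of $a$ and $D^ua$.
\end{defn}

The conjugacy $h$ does not usually belong to this space. In low dimensions,
however, it can be corrected by sliding points along the leaves.

\begin{thm}\label{leaf}
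Suppose that $u\leq 3$, and let $\epsilon>0$. Then there is a continuous
path $a_\tau$, $0\leq\tau\leq 1$, in $C^1_u(M,N)$ such that each $a_\tau$
is uniformly within $\epsilon$ of $h$, each $D^ua_\tau$ maps $E^u_x$
isomorphically onto $E^u_{a_\tau(x)}$ for every $x$, and
$$a_1=g^{-1}\circ a_0\circ f .$$
\end{thm}

\begin{proof}
Call a homeomorphism $\theta$ of $M$ a {\em slide} if it preserves each
unstable leaf and $d^u(x,\theta x)$ is bounded. In a continuous family of
slides, the bound is required to be uniform. Let $X$ be either $M$ or
$M\times\R$, foliated by the unstable leaves in each copy of $M$. We
consider maps $a:X\to N$ of the form $a=h\theta$ or
$a(x,\tau)=h\theta_\tau(x)$, where $\theta$ is a slide, or $\theta_\tau$ a
continuous family of slides. Say that $a$ is {\em regular} on an open set
if its leafwise derivative exists there, and is continuous and injective.

Suppose that $a$ is regular near a closed set $A\subset X$, and let $K$ be
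a compact subset of a foliation chart $D\cong\R^u\times\R^m$ of $X$. We
claim that there is a compactly supported sliced isotopy $\omega_\sigma$ of
$D$, with $\omega_0=\mathrm{id}$, which is stationary near $A\cap D$, and
for which $a\circ\omega_1^{-1}$ is regular near $A\cup K$.

We first express $a$ in coordinates. If $x$ and $x'$ lie in one plaque of
$D$, then $d^u(\theta x,\theta x')$ is bounded independently of the plaque.
Since $g^{-j}h\theta=hf^{-j}\theta$ and $h$ is uniformly continuous, there
is a $k$ such that $d(g^{-j}ax,g^{-j}ax')\leq\delta_0$ for all $j\geq k$.
Set $y_t=g^{-k}a(0,t)$, and trivialize the bundle $E^u_{y_t}$ over
$\R^m$. By (A), we may then write
$$a(\xi,t)=g^k\kappa_{y_t}\bigl(\phi_t(\xi)\bigr).$$
The sliced map $\phi:D\to\R^u\times\R^m$ so defined is continuous and
injective, and hence is an open embedding. It is regular on an open set
exactly when $a$ is. Let $\Gamma$ be the sliced smoothing of $D$ induced by
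$\phi$.

Next, we interpolate between $\Gamma$ and the standard structure. Let
$O\subset D$ be a neighborhood of $A\cap D$ on which $\phi$ is regular, and
let $\beta:D\to[0,1]$ be a smooth function, supported in $O$, which equals
1 near $A\cap D$. By mollification and a partition of unity, we can find a
smooth sliced map $\tilde\phi$ on $O$ such that $\tilde\phi-\phi$ and
$\partial_\xi(\tilde\phi-\phi)$ are smaller than any prescribed positive
continuous function. We may thus arrange that
$$\phi'=\beta\phi+(1-\beta)\tilde\phi$$
is regular on $O$. The sliced smoothing induced by $\phi'$ is standard off
the support of $\beta$, and so extends to a sliced smoothing $\Sigma$ of
$D$. It agrees with $\Gamma$ near $A\cap D$. Since $\Sigma$ has an atlas of
regular charts, any sliced map which is a local diffeomorphism with respect
to $\Sigma$ is regular.

Now let $L\subset D$ be a relatively compact open neighborhood of $K$, and
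set $Y=(A\cap D)\cup(D-L)$. Regard $D\times\R$ as sliced over
$\R^m\times\R$, and call the last coordinate $\sigma$. Prescribe the sliced
smoothing $\Gamma\times\R$ near $(Y\times\R)\cup(D\times\{0\})$, and
$\Sigma\times\R$ near $K\times\{1\}$. These prescriptions agree near the
intersection of the two closed sets. Theorem \ref{ext}, applied to the
compact set $\overline L\times[0,1]$, therefore extends them to a sliced
smoothing $\Xi$ of a neighborhood of $D\times[0,1]$. Let $\Xi_\sigma$ be
the induced smoothing of $D\times\{\sigma\}$.

Choose a $\Xi$-smooth vector field which projects to
$\partial/\partial\sigma$ on $\R^m\times\R$, and which equals
$\partial/\partial\sigma$ near $Y\times[0,1]$. Then $Y\times[0,1]$ is a
union of trajectories, while the other trajectories are confined to
$\overline L\times[0,1]$. The flow thus exists for $0\leq\sigma\leq1$, and
yields sliced diffeomorphisms
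$$\omega_\sigma:(D,\Gamma)\to(D,\Xi_\sigma)$$
which are the identity near $Y$. Hence $\phi\circ\omega_1^{-1}$ is a local
diffeomorphism with respect to $\Xi_1$. As $\Xi_1=\Sigma$ near $K$, this
map is regular near $K$, and the claim is proved.

We now use the claim twice. First take $X=M$, $a=h$, and $A=\emptyset$.
Cover $M$ by finitely many compact subsets of charts, and treat them in
turn, adding each to $A$ once it has been treated. The result is a slide
$\theta$, joined to the identity by a path of slides, such that $h\theta$
is regular. The slide $f^{-1}\theta f$ has the same two properties, because
$hf^{-1}\theta f=g^{-1}(h\theta)f$.

There is consequently a continuous family of slides $\theta_\tau$ which
equals $\theta$ for $\tau\leq 1/3$, and $f^{-1}\theta f$ for
$\tau\geq 2/3$. Repeat the procedure on $X=M\times\R$, starting with
$A=M\times(\R-(0,1))$. This makes $h\theta_\tau$ into a continuous path of
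regular maps in $C^1_u(M,N)$, without changing it at $\tau=0,1$. Since
these maps take small plaques into local unstable disks, their leafwise
derivatives have image $E^u$. Finally, set
$$a_\tau=g^{-\ell}\,h\theta_\tau\,f^\ell=h\circ(f^{-\ell}\theta_\tau f^\ell).$$
The slides $f^{-\ell}\theta_\tau f^\ell$ move points by at most
$C\lambda^\ell$, so any large $\ell$ gives the required path.
\end{proof}

The use of a vector field to pass from a concordance to an isotopy is
classical \cite{KS}. Leafwise smoothing results of a related kind, for
surface laminations of 3-manifolds, were proved by Calegari \cite{Ca}.

The maps $a_\tau$ are merely continuous across the leaves. Because the
foliation is not smooth, mollifying them in ambient coordinates might ruin
their leafwise derivatives. We instead use a partition of unity adapted to
the dynamics.

\begin{lem}\label{dense}
The smooth functions are dense in $C^1_u(M,\R)$.
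\end{lem}

\begin{proof}
Given $a\in C^1_u(M,\R)$ and $x\in M$, define a smooth function near $x$ by
$$p_x(y)=a(x)+D^ua\bigl((\exp_x^{-1}y)^u\bigr).$$
Both $p_x-a$ and $D^u(p_x-a)$ are jointly continuous in $(x,y)$, and vanish
when $y=x$.

Fix a small $\delta>0$, and a finite smooth partition of unity
$\{\beta_k\}$ whose supports have diameter at most $\delta$. For
$0<r<\delta$, let $\{\alpha_i\}$ be a finite smooth partition of unity with
supports of diameter at most $r$, and with $\sum|d\alpha_i|\leq C/r$. For
$n\geq 1$, consider the support $Z$ of one of the products
$\alpha_i\cdot(\beta_k\circ f^{-n})$, and put
$$d_n(x,y)=\max_{0\leq j\leq n}d(f^{-j}x,f^{-j}y).$$
If $x,y\in Z$ and $d_n(x,y)\leq\delta_0$, then (B) gives
$d_n(x,y)\leq 2C\delta\leq\delta_0/2$, provided $\delta$ was chosen small
enough. Thus $d_n\leq\delta_0$ is an equivalence relation on $Z$. Its
classes are relatively open, and hence compact and finite in number.
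Splitting each product according to these classes, we obtain a smooth
partition of unity $\{\psi_\nu\}$ whose supports have $d$-diameter at most
$r$ and $d_n$-diameter at most $\delta_0$. Since $f^{-n}$ contracts $E^u$,
$$\sum_\nu|D^u\psi_\nu|\leq C/r,$$
with $C$ independent of $r$ and $n$.

Choose $x_\nu\in\operatorname{supp}\psi_\nu$, write $p_\nu=p_{x_\nu}$, and
set $\bar a=\sum\psi_\nu p_\nu$. For
$y\in\operatorname{supp}\psi_\nu$, property (C) provides a point $z$ with
$d^u(x_\nu,z)\leq Cr$ and $d(z,y)\leq C\lambda^n$. Integrating along the
leaf from $x_\nu$ to $z$, we find that $(p_\nu-a)(z)=o(r)$ as $r\to0$,
uniformly in $n$, $\nu$ and $y$. By uniform continuity, we may then choose
$n=n(r)$ so large that $(p_\nu-a)(y)=o(r)$ as well. Hence
$\bar a\to a$ uniformly, and
$$D^u(\bar a-a)=\sum_\nu(p_\nu-a)\,D^u\psi_\nu
+\sum_\nu\psi_\nu\,D^u(p_\nu-a)$$
also tends uniformly to zero.
\end{proof}

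Replacing $f$ and $g$ by their inverses, we obtain the corresponding
statements for the stable foliation and the space $C^1_s(M,N)$.

\section{Conjugacies}

The point $h(x)$ is characterized by its entire $g$-orbit. We will
approximate it by a point characterized by a long finite orbit segment,
subject to $u$ conditions at the final time and $s$ conditions at the
initial time. Boundary value problems of this type go back to Shilnikov
\cite{Sh}.

By a {\em final condition} we will mean a smooth vector bundle $F\to N$ of
rank $u$, together with a smooth map $(z,y)\mapsto P(z,y)\in F_z$, defined
near the diagonal of $N\times N$, such that $P(z,z)=0$ and
$$\partial_yP(z,z):E^u_z\longrightarrow F_z$$
is an isomorphism for all $z$. To construct one, let $F$ be the quotient of
$TN$ by a smooth sub-bundle complementary to $E^u$, and let $P(z,y)$ be the
image of $\exp_z^{-1}y$. An {\em initial condition} $Q$ is defined in the
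same way, with $E^s$ in place of $E^u$. Derivatives in $z$ are taken with
respect to some fixed connection.

If $P$ is a final condition, so is $P'(z,y)=P(gz,gy)$, which takes values
in $g^*F$. Let $J:g^*F\to F$ be a smooth isomorphism close to the
continuous isomorphism
$(\partial_yP|_{E^u})\circ(\partial_yP'|_{E^u})^{-1}$. Then
$$P_\tau=(1-\tau)P+\tau JP',\qquad 0\leq\tau\leq1,$$
is a path of final conditions. We fix such a path, and also a path
$Q_\tau$ of initial conditions obtained in the same manner. Thus
\begin{equation}\label{shift}
\begin{aligned}
P_1(z,y)=0&\iff P_0(gz,gy)=0,\\
Q_1(z,y)=0&\iff Q_0(gz,gy)=0 .
\end{aligned}
\end{equation}

\begin{lem}\label{bvp}
There are constants $C_1$ and $n_0$ and, for each sufficiently small
$\delta>0$, an $\epsilon_0>0$ with the following property. Let $n\geq n_0$,
$\tau\in[0,1]$ and $\epsilon\leq\epsilon_0$, and let $w,z_+,z_-\in N$
satisfy $d(z_\pm,g^{\pm n}w)<\epsilon$. Then the equations
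\begin{equation}\label{ends}
P_\tau(z_+,g^ny)=0,\qquad Q_\tau(z_-,g^{-n}y)=0
\end{equation}
have exactly one solution $y$ with
$\max_{|j|\leq n}d(g^jy,g^jw)\leq\delta$. For this solution the maximum is
at most $C_1\epsilon$, and the $y$-derivative of the system (\ref{ends}) is
invertible.
\end{lem}

\begin{proof}
Put $w_j=g^jw$, and write $g^jy=\exp_{w_j}\xi_j$ for $|j|\leq n$. Identify
the fibers of our bundles at $z_\pm$ with those at $w_{\pm n}$ by parallel
transport. We must then solve $G(\xi)=0$, where the components of $G$ are
$$\xi_{j+1}-\exp_{w_{j+1}}^{-1}\bigl(g\exp_{w_j}\xi_j\bigr),
\qquad -n\leq j<n,$$
together with $P_\tau(z_+,\exp\xi_n)$ and $Q_\tau(z_-,\exp\xi_{-n})$. We
use the maximum norm on both the source and the target, which have the same
dimension. Let $T$ be the derivative of $G$ at $\xi=0$ in the special case
$z_\pm=w_{\pm n}$. Then
$$|G(0)|\leq C\epsilon,\qquad
\|DG(\xi)-T\|\leq C(\delta+\epsilon)\quad\mbox{for }|\xi|\leq\delta,$$
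with $C$ independent of $n$, $\tau$ and $w$.

Suppose that $|T\xi|\leq1$. Summing geometric series, we get
$$|\xi^s_j|\leq\lambda^{n+j}|\xi^s_{-n}|+C,\qquad
|\xi^u_j|\leq\lambda^{n-j}|\xi^u_n|+C,$$
while the last two components of $T$ give
$$|\xi^u_n|\leq C(|\xi^s_n|+1),\qquad
|\xi^s_{-n}|\leq C(|\xi^u_{-n}|+1).$$
As soon as $C\lambda^{2n}\leq1/2$, these inequalities bound
$|\xi^u_n|+|\xi^s_{-n}|$, and hence $|\xi|$, by a constant. Thus $T$ is
invertible, and $\|T^{-1}\|$ is uniformly bounded. If first $\delta$ and
then $\epsilon_0$ are taken small, the map $\xi\mapsto\xi-T^{-1}G(\xi)$
sends the ball $|\xi|\leq\delta$ to itself, with Lipschitz constant at most
$1/2$. Its unique fixed point has norm at most
$2\|T^{-1}\|\,|G(0)|\leq C_1\epsilon$, and $DG$ is invertible there.
Finally, the orbit of any vector in the kernel of the $y$-derivative of
(\ref{ends}) gives an element of the kernel of $DG$, and so must vanish.
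\end{proof}

We can now prove our main result.

\begin{thm}\label{main}
Let $h:M\to N$ be a topological conjugacy between Anosov diffeomorphisms
$f$ and $g$ of closed connected manifolds. Suppose that the stable and
unstable bundles both have rank at most 3, as is always the case when
$\dim M=4$. Then $h$ is a uniform limit of diffeomorphisms $\Phi:M\to N$
such that $\Phi\circ f\circ\Phi^{-1}$ is smoothly isotopic to $g$. In
particular, $M$ and $N$ are diffeomorphic.
\end{thm}

\begin{proof}
Since $P_\tau$ vanishes on the diagonal,
$\partial_zP_\tau=-\partial_yP_\tau$ there. By compactness, there is
therefore an $\eta>0$ such that
\begin{equation}\label{cone}
\partial_zP_\tau(z,y)\,v\neq0\quad\mbox{whenever}\quad
d(z,y)\leq\eta\ \mbox{ and }\ |v^s|<\eta|v^u|,
\end{equation}
and such that the analogous statement, with $u$ and $s$ exchanged, holds
for $Q_\tau$. Choose $\delta<\min(\delta_0,\eta/2)$ small enough for Lemma
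\ref{bvp} to apply. Then choose $\epsilon<\min(\epsilon_0,\eta/2)$ so that
$\Lambda C_1\epsilon<\delta$, where $\Lambda\geq1$ is a Lipschitz constant
for $g^{-1}$.

Let ${\mathcal A}\subset C^1_u(M,N)$ be the open set of maps $a$ such that
$\sup d(a,h)<\epsilon$ and
$$|(D^ua\,v)^s|<\eta\,|(D^ua\,v)^u|\qquad\mbox{for all non-zero }v\in E^u .$$
Theorem \ref{leaf} gives a path $a_\tau$ in ${\mathcal A}$ with
$a_1=g^{-1}a_0f$. We may take this path to consist of smooth maps, and to
be continuous in the ordinary $C^1$ topology. Indeed, embed $N$ in a
Euclidean space, and fix a smooth retraction of a neighborhood onto $N$. By
Lemma \ref{dense}, smooth maps are dense in $C^1_u(M,N)$. Subdivide $[0,1]$
finely, and approximate $a_\tau$ at each division point by a smooth map
$\bar a_\tau$. Since $a\mapsto g^{-1}af$ is continuous on $C^1_u(M,N)$, we
may take $\bar a_1=g^{-1}\bar a_0f$. Now interpolate linearly, and retract
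to $N$. If the subdivision and the approximations are fine enough, the new
path stays in ${\mathcal A}$.

The same argument applies to $f^{-1}$ and $g^{-1}$. After reversing the
resulting path, we obtain smooth maps $b_\tau$, lying in the corresponding
open subset of $C^1_s(M,N)$, with $b_1=g^{-1}b_0f$.

Let $n\geq n_0$. For $x\in M$, apply Lemma \ref{bvp} with $w=h(x)$,
$z_+=a_\tau(f^nx)$ and $z_-=b_\tau(f^{-n}x)$; this is legitimate because
$g^{\pm n}w=h(f^{\pm n}x)$. Call the solution $\Phi_\tau(x)$, so that
\begin{equation}\label{phi}
P_\tau\bigl(a_\tau(f^nx),\,g^n\Phi_\tau(x)\bigr)=0,\qquad
Q_\tau\bigl(b_\tau(f^{-n}x),\,g^{-n}\Phi_\tau(x)\bigr)=0 .
\end{equation}
The map $h$ does not occur in these equations, and only serves to select a
solution. The implicit function theorem continues this solution to nearby
values of $(x,\tau)$. Since $C_1\epsilon<\delta$, the uniqueness assertion
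of Lemma \ref{bvp} shows that the continuation is again $\Phi_\tau(x)$.
Thus each $\Phi_\tau:M\to N$ is smooth, and $\Phi_\tau$ depends
continuously on $\tau$ in the $C^1$ topology. Moreover, (B) gives
\begin{equation}\label{close}
d\bigl(\Phi_\tau(x),h(x)\bigr)\leq C\lambda^n .
\end{equation}

We next show that $\Phi_\tau$ is a local diffeomorphism when $n$ is large.
Consider the linear maps
$$\partial_zP_\tau\bigl(a_\tau(x),y\bigr)\circ Da_\tau(x),\qquad
x\in M,\quad \tau\in[0,1],\quad d(a_\tau(x),y)\leq\eta .$$
They form a compact family which does not depend on $n$. By (\ref{cone})
and the definition of ${\mathcal A}$, each of them is injective on $E^u_x$.
Hence there is a constant $R$ such that $|v^u|\leq R|v^s|$ for every $v$ in
the kernel of any of them. Similarly, after enlarging $R$, the kernels of
the maps $\partial_zQ_\tau\circ Db_\tau$ satisfy $|v^s|\leq R|v^u|$.

Now suppose that $D\Phi_\tau(v)=0$. The two arguments of $P_\tau$ in
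(\ref{phi}) are at distance at most $\epsilon+\delta<\eta$. Differentiating
the first equation therefore shows that $Df^nv$ lies in one of the kernels
just considered, and so
$$\lambda^{-n}|v^u|\leq|Df^nv^u|\leq R\,|Df^nv^s|\leq R\lambda^n|v^s| .$$
The second equation likewise gives $|v^s|\leq R\lambda^{2n}|v^u|$. If
$R\lambda^{2n}<1$, it follows that $v=0$.

For large $n$, each $\Phi_\tau$ is thus a covering map. By (\ref{close}),
it is also homotopic to $h$, and so is surjective on fundamental groups.
Hence it is a diffeomorphism.

Finally, we compare the two ends of the path. Put
$y=g^{-1}\Phi_0(fx)$. Since $ga_1=a_0f$ and $gb_1=b_0f$, the equations
(\ref{phi}) for $\Phi_0(fx)$ read
$$P_0\bigl(g\,a_1(f^nx),\,g\,g^ny\bigr)=0,\qquad
Q_0\bigl(g\,b_1(f^{-n}x),\,g\,g^{-n}y\bigr)=0 .$$
By (\ref{shift}), the point $y$ therefore solves the equations defining
$\Phi_1(x)$. Furthermore, for $|j|\leq n$,
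$$d\bigl(g^jy,g^jh(x)\bigr)\leq
\Lambda\,d\bigl(g^j\Phi_0(fx),g^jh(fx)\bigr)\leq\Lambda C_1\epsilon<\delta .$$
By uniqueness, $\Phi_1=g^{-1}\Phi_0f$. Thus $g\,\Phi_\tau\Phi_0^{-1}$ is a
$C^1$-continuous path of diffeomorphisms from $g$ to $\Phi_0f\Phi_0^{-1}$,
and any such path can be smoothed with its endpoints fixed. Taking
$\Phi=\Phi_0$, and letting $n\to\infty$ in (\ref{close}), we obtain the
theorem.
\end{proof}

No transitivity has been assumed, and neither map need be algebraic. The
conclusion that $M$ and $N$ are diffeomorphic also holds if $f$ and $g$ are
only $C^1$, since structural stability lets us replace them by smooth
approximations. On the other hand, the examples of \cite{FJ} show that the
restriction on the ranks cannot simply be dropped. Nor can one expect a
smooth conjugacy: on $T^4$, de la Llave \cite{dlL} has shown that this may
fail even when corresponding periodic orbits have the same eigenvalues.

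\section{Exotic Tori}

Exotic smooth structures have to be reckoned with whenever one studies
Anosov systems on a manifold known only to be homeomorphic to an
infranilmanifold. In dimension $\geq5$, Davis showed that they disappear on
a finite cover; see the appendix to Fisher, Kalinin and Spatzier
\cite{FKS}. That argument uses surgery theory, and so dimension 4 requires
separate treatment in \cite{FKS}, where the hypothesis of a higher-rank
action is available. Theorem \ref{main} shows that, in this dimension, a
single Anosov diffeomorphism suffices, and that no cover is needed.

\begin{thm}\label{torus}
Let $M$ be a closed smooth 4-manifold which is homotopy equivalent to an
infranilmanifold $N$, for example to $T^4$. If $M$ admits an Anosov
diffeomorphism $f$, then there is a diffeomorphism $\Phi:M\to N$ such that
$\Phi f\Phi^{-1}$ is smoothly isotopic to a hyperbolic affine automorphism
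of $N$.
\end{thm}

\begin{proof}
Homotopy equivalent closed aspherical 4-manifolds with virtually polycyclic
fundamental group are homeomorphic \cite[\S 11.5]{FQ}, so $M$ is
homeomorphic to $N$. The theorem of Franks and Manning \cite{Fr,Ma} asserts
that an Anosov diffeomorphism of a manifold homeomorphic to $N$ is
topologically conjugate to a hyperbolic affine automorphism $g$ of $N$.
(The smooth structure on the source need not be the standard one; see
\cite{FKS}, and, for a purely topological proof in the case of tori,
\cite{Hi}. On the need to allow affine maps, see \cite{De}.) Since $g$ is
an Anosov diffeomorphism for the standard smooth structure on $N$, Theorem
\ref{main} applies.
\end{proof}

This does not decide whether exotic 4-tori exist; it says that none can
carry an Anosov diffeomorphism. Our argument also leaves open the parallel
question for expanding maps, where the leaves would have dimension 4.

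Even for the standard torus, Theorem \ref{torus} determines which smooth
mapping classes have Anosov representatives, without requiring any
knowledge of the mapping class group itself.

\begin{cor}
An element of $\pi_0\,\mathrm{Diff}(T^4)$ contains an Anosov diffeomorphism
if and only if it is conjugate to the class of a hyperbolic matrix in
$GL(4,{\mathbb Z})$.
\end{cor}

\begin{proof}
An affine map of $T^4$ is isotopic to its linear part, so the condition is
necessary by Theorem \ref{torus}. It is sufficient because any smooth
conjugate of an Anosov diffeomorphism is again Anosov.
\end{proof}

\end{document}
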